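\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\epsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\nh}[1]{\|#1\|_{1/2}}

\title{Pathwise stability of SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how far the driving function $\sqrt\kappa B$ of chordal $\SLE_\kappa$ can be moved, with full knowledge of the Brownian path, before it ceases to generate a curve. For $\kappa\in(0,8)$ this distance, measured in the H\"older-$1/2$ norm, is a.s.\ equal to a constant $\lambda_\kappa$ given by an eigenvalue problem. If $\lambda<\lambda_\kappa$, then a.s.\ every function $\sqrt\kappa B+h$ with $\nh h\le\lambda$ generates a simple curve, and the curve is a H\"older continuous function of $h$ for the uniform norm. If $\lambda>\lambda_\kappa$, then a.s.\ one of these functions generates no curve at all. The constant $\lambda_\kappa$ is positive exactly when $\kappa<4$, and it tends to $4$ as $\kappa\to0$. Thus Lind's deterministic criterion and the simple phase of SLE are the two ends of one critical curve.
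\end{abstract}

\section{Introduction}

Chordal SLE is the solution of Loewner's equation with a Brownian driving function. The first fact one needs about it is that it is described by a continuous curve. This was proved by Rohde and Schramm~\cite{RS} for $\kappa\ne8$ and by Lawler, Schramm and Werner~\cite{LSW} for $\kappa=8$. Both proofs are probabilistic, and they give no information on driving functions that are merely close to a Brownian path. General background can be found in~\cite{lawler}.

A separate, deterministic theory covers driving functions for which
$$
\nh h:=\sup_{s\ne t}\frac{|h(t)-h(s)|}{|t-s|^{1/2}}
$$
is finite. Marshall and Rohde~\cite{MR} showed that a function of small norm generates a simple curve, and Lind~\cite{lind} found the optimal condition $\nh h<4$. Under this condition the curve depends continuously on the driving function, while functions asymptotic to $4\sqrt{1-t}$ can produce infinite spirals~\cite{LMR}. Brownian paths have infinite norm, so none of this applies to them.

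There has been some progress toward joining the two theories. Friz and Shekhar~\cite{FS} expressed the derivative of the Loewner map as a pathwise integral. They deduced that the curve exists for a class of It\^o processes with diffusivity below $2$ and a finite energy drift. There, as in any use of Girsanov's theorem, the exceptional null set depends on the perturbation. A common null set was obtained for the one-parameter family $\sqrt\kappa B$ by Johansson Viklund, Rohde and Wong~\cite{VRW}, and for all $\kappa<8/3$ by Friz, Tran and Yuan~\cite{FTY}. We know of no earlier result that covers a whole ball of perturbations of a Brownian path.

Let us fix the notation. For a continuous real function $W$ with $W_0=0$, let $g_t$ solve
\begin{equation}\label{e.loewner}
\partial_tg_t(z)=\frac2{g_t(z)-W_t}\,,\qquad g_0(z)=z\,,
\end{equation}
and let $H_t$ be the set of points of the upper half plane $\HH$ for which the solution exists up to time $t$. We say that $W$ \emph{generates a curve} on $[0,T]$ if there is a continuous $\gamma:[0,T]\to\overline\HH$ such that $H_t$ is the unbounded component of $\HH\setminus\gamma[0,t]$ for every $t\le T$. With $B$ a standard Brownian motion, $W=\sqrt\kappa B$ gives $\SLE_\kappa$.

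Schramm and Zhou~\cite{SZ} measured the margin by which $\SLE_\kappa$ avoids the real line. The probability that it comes within $\eps$ of $[1,2]$ is of order $\eps^{8/\kappa-2}$ when $\kappa<4$, and of order $1/|\log\eps|$ when $\kappa=4$. We ask how large the margin is in terms of the driving function. For $\kappa>0$ and $\lambda\ge0$ set $m(y):=y^{-4/\kappa}\,e^{(2\lambda y-y^2)/(2\kappa)}$ and
\begin{equation}\label{e.rho}
\rho(\kappa,\lambda):=\inf_{0\ne f\in C_c^\infty(0,\infty)}\frac{\frac\kappa2\int f'(y)^2\,m(y)\,dy}{\int f(y)^2\,m(y)\,dy}\,,
\qquad
\lambda_\kappa:=\inf\{\lambda\ge0:\rho(\kappa,\lambda)\le1\}\,.
\end{equation}
For $\ell\in(0,1]$, let $\mathcal H_{\lambda,\ell}$ be the set of functions $h$ on $[0,1]$ such that $h(0)=0$ and $|h(t)-h(s)|\le\lambda|t-s|^{1/2}$ whenever $|t-s|\le\ell$. Thus $\mathcal H_{\lambda,1}$ is the ball $\{\nh h\le\lambda\}$. Here is the main result.

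\begin{theorem}\label{t.main}
Let $\kappa\in(0,8)$.

{\rm(i)} If $0\le\lambda<\lambda_\kappa$, then there is an $\alpha=\alpha(\kappa,\lambda)>0$ such that a.s.\ the following holds for every $\ell\in(0,1]$. For all $h\in\mathcal H_{\lambda,\ell}$, the function $\sqrt\kappa B+h$ generates a simple curve $\gamma^h$ on $[0,1]$, with $\gamma^h(0,1]\subset\HH$. Moreover, there is a finite $C=C(B,\kappa,\lambda,\ell)$ such that
\begin{equation}\label{e.holder}
|\gamma^h(t)-\gamma^{\tilde h}(\tilde t)|\le C\,\bigl(\|h-\tilde h\|_\infty+|t-\tilde t|\bigr)^\alpha
\end{equation}
for all $h,\tilde h\in\mathcal H_{\lambda,\ell}$ and $t,\tilde t\in[0,1]$.

{\rm(ii)} If $\lambda>\lambda_\kappa$, then a.s.\ there is a nondecreasing $h\in\mathcal H_{\lambda,1}$ such that $\sqrt\kappa B+h$ does not generate a curve on $[0,1]$.
\end{theorem}

So $\lambda_\kappa$ is a.s.\ the H\"older-$1/2$ distance from $\sqrt\kappa B$ to the set of driving functions that do not generate a curve. We will see that
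\begin{equation}\label{e.bounds}
\lambda_\kappa\ge2\bigl(\sqrt{4+\kappa}-\sqrt{2\kappa}\bigr)>0\ \text{ for }\kappa<4,\qquad
\lambda_\kappa=0\ \text{ for }\kappa\ge4,\qquad
\lim_{\kappa\to0}\lambda_\kappa=4\,.
\end{equation}
For example, one may add to the driving function of $\SLE_2$ any function of norm at most $0.89$, chosen after looking at the entire Brownian path, and the result is still a simple curve. For $\SLE_{8/3}$ and $\SLE_3$ the norms $0.54$ and $0.39$ are allowed. On the other hand, $\SLE_4$ and $\SLE_6$ are destroyed by perturbations of arbitrarily small norm. We do not decide the case $\lambda=\lambda_\kappa>0$, and we do not treat $\kappa\ge8$.

Functions of finite energy, that is, with $h'\in L^2[0,1]$, belong to $\bigcup_\ell\mathcal H_{\lambda,\ell}$ for every $\lambda>0$. This has the following consequence.

\begin{corollary}\label{c.dyn}
Let $\kappa\in(0,4)$. Almost surely, $\sqrt\kappa B+h$ generates a simple curve on $[0,1]$ for every $h$ of finite energy with $h(0)=0$, and the curve is continuous in $h$ for the energy norm. If $B$ evolves by the stationary Ornstein--Uhlenbeck dynamics on Wiener space, then a.s.\ there is no exceptional time at which $\sqrt\kappa B$ fails to generate a simple curve on $[0,1]$.
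\end{corollary}

The proof of (i) uses no moment estimate for the derivative of the Loewner map. The Brownian path enters only through its oscillations and through real diffusions that dominate the effect of all perturbations at once. Three earlier ideas are involved. The role of $\lambda\sqrt{T-t}$ as the worst perturbation comes from~\cite{lind}. The principle that exceptional times appear when an Ornstein--Uhlenbeck type eigenvalue drops below $1$ comes from the work of Davis~\cite{davis} and Greenwood and Perkins~\cite{GP} on slow points. The passage from a positive density of good scales to a H\"older bound is familiar from random welding~\cite{AJKS}. For (ii) we follow the ratio $g_t'(x)/(g_t(x)-W_t)$, whose power $8/\kappa-1$ is the local martingale studied in~\cite{SZ}. It is shown there that for SLE this ratio tends to zero when $x$ is swallowed. We choose $h$ so that it oscillates instead.

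In Section~\ref{s.crit} we study $\lambda_\kappa$ and relate it to the survival of the backward Loewner flow on the real line. Section~\ref{s.small} contains the proofs of Theorem~\ref{t.main}(i) and Corollary~\ref{c.dyn}. Theorem~\ref{t.main}(ii) is proved in Section~\ref{s.large}.

\section{The critical norm and its properties}\label{s.crit}

\subsection{Basic properties}

For $y>0$ define
$$
b(y):=\frac12\Bigl(\lambda-y-\frac4y\Bigr),\qquad
\LL f:=\frac\kappa2f''+bf'=\frac\kappa2\,\frac{(mf')'}m\,.
$$
The operator $\LL$ arises as follows. Suppose that $W=\sqrt\kappa B+h$ with $h(T)-h(T-r)=\lambda\sqrt r$, and put $\beta_r:=B_T-B_{T-r}$. If $x$ is real and $\xi_r:=g_{T-r}(x)-W_{T-r}>0$, then
\begin{equation}\label{e.back}
d\xi_r=-\frac2{\xi_r}\,dr+\sqrt\kappa\,d\beta_r+\lambda\,d\sqrt r\,.
\end{equation}
In the time $v=\log r$, the process $\eta_v:=\xi_r/\sqrt r$ satisfies
\begin{equation}\label{e.eta}
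d\eta_v=b(\eta_v)\,dv+\sqrt\kappa\,d\tilde\beta_v\,,
\end{equation}
where $d\tilde\beta_v=d\beta_r/\sqrt r$ is again a Brownian increment. The generator of $\eta$ is $\LL$.

\begin{prop}\label{p.rho}
The function $\rho$ is positive and continuous. It is strictly decreasing in $\lambda$, equals $1/2+2/\kappa$ at $\lambda=0$, and tends to $0$ as $\lambda\to\infty$. There is a positive increasing function $\phi$ on $(0,\infty)$ with $\LL\phi=-\rho\,\phi$. Moreover, \eqref{e.bounds} holds.
\end{prop}

In particular, $\rho>1$ for $\lambda<\lambda_\kappa$ and $\rho<1$ for $\lambda>\lambda_\kappa$.

\begin{proof}
The substitution $f=\psi/\sqrt m$ turns the numerator in~\eqref{e.rho} into
\begin{equation}\label{e.schr}
\frac\kappa2\int\Bigl(\psi'-\frac{b\,\psi}\kappa\Bigr)^2=\int\Bigl(\frac\kappa2\,\psi'^2+Q\,\psi^2\Bigr),
\qquad Q(y):=\frac{(y+4/y-\lambda)^2}{8\kappa}+\frac1{y^2}-\frac14\,,
\end{equation}
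and the denominator into $\int\psi^2$. A small change of $(\kappa,\lambda)$ multiplies $Q+1$ by a factor that is uniformly close to $1$, so $\rho$ is continuous. Since $Q\to\infty$ at both ends of $(0,\infty)$, the infimum is attained in the closure of $C_c^\infty$ by a positive ground state $\psi$, and $\phi:=\psi/\sqrt m$ solves $\LL\phi=-\rho\phi$. If $\rho$ were $0$, then $\psi$ would be a multiple of $\sqrt m$, which is impossible because $\int Q\,m=\infty$. Hence $m\phi'$ is strictly decreasing. If it were nonpositive somewhere, then $\phi'\le-c/m$ near infinity for some $c>0$, and $\phi$ would change sign. Thus $\phi'>0$.

Integration by parts gives Barta's inequality: for every positive $\Phi\in C^2$ and every $f\in C_c^\infty(0,\infty)$,
\begin{equation}\label{e.barta}
\frac\kappa2\int f'^2\,m\ \ge\ \int\frac{-\LL\Phi}\Phi\,f^2\,m\,.
\end{equation}
Let $\lambda'<\lambda$, and use~\eqref{e.barta} at the parameter $\lambda'$, with $\Phi$ the function $\phi$ of the parameter $\lambda$. The ratio on the right is $\rho(\kappa,\lambda)+(\lambda-\lambda')\phi'/(2\phi)$. Letting $f$ tend to the ground state for $\lambda'$ and using Fatou's lemma, we get $\rho(\kappa,\lambda')>\rho(\kappa,\lambda)$.

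When $\lambda=0$, the function $y^{1+4/\kappa}$ is a positive eigenfunction in the form domain, with eigenvalue $1/2+2/\kappa$. This gives $\rho(\kappa,0)$, and shows that $\lambda_\kappa=0$ for $\kappa\ge4$. A cutoff function equal to $1$ on $[\lambda/2,3\lambda/2]$ shows that $\rho\to0$ as $\lambda\to\infty$.

For $\kappa<4$, take $\Phi=y^q$ in~\eqref{e.barta}, with $q:=\sqrt{2(4+\kappa)/\kappa}$. Minimizing $-\LL\Phi/\Phi$ over $y$ gives
$$
\rho\ge\frac q2\Bigl(1-\frac{\lambda^2}{4\,(4+\kappa-\kappa q)}\Bigr),
$$
and the right side exceeds $1$ when $\lambda<2(\sqrt{4+\kappa}-\sqrt{2\kappa})$. Finally, a bump $\psi$ of width $\kappa^{1/3}$ centered at $y=2$ in~\eqref{e.schr} gives $\rho(\kappa,4)=O(\kappa^{1/3})$. So $\lambda_\kappa\le4$ for small $\kappa$, and~\eqref{e.bounds} follows.
\end{proof}

\subsection{Survival estimate}

Let $\beta$ be a Brownian motion and $c_*>0$. For $x,t>0$, let $\mathcal R(x,t)$ be the event that, for at least one choice of the sign, the solution of
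\begin{equation}\label{e.xi}
\xi_r=x+\lambda\sqrt{x^2+r}\pm\sqrt\kappa\,\beta_r-\int_0^r\frac{c_*}{\xi_s}\,ds
\end{equation}
stays positive on $[0,t]$.

\begin{lemma}\label{l.comp}
The event $\mathcal R(x,t)$ occurs if there are a sign and a positive continuous function $X$ on $[0,t]$ such that
$X_r\le x+\lambda\sqrt r\pm\sqrt\kappa\,\beta_r-\int_0^rc_*\,ds/X_s$ for all $r\le t$.
\end{lemma}

\begin{proof}
While $\xi$ is positive we have $(X_r-\xi_r)^+\le\int_0^rc_*(X_s-\xi_s)^+/(X_s\xi_s)\,ds$. Gronwall's inequality gives $\xi\ge X$, so $\xi$ cannot reach $0$.
\end{proof}

\begin{prop}\label{p.surv}
If $\lambda<\lambda_\kappa$, then there are $c_*\in(0,2)$, $p>1$ and $C<\infty$ such that
$P\bigl(\mathcal R(x,t)\bigr)\le C\,(x^2/t)^p$ for all $x,t>0$.
\end{prop}

\begin{proof}
Put $\eta_v:=\sqrt{2/c_*}\;\xi_r/\sqrt{x^2+r}$, where $e^v=1+r/x^2$. Then $\eta_0$ does not depend on $x$, and $\eta$ solves~\eqref{e.eta} with $(\kappa,\lambda)$ replaced by $(2\kappa/c_*,\lambda\sqrt{2/c_*})$. Choose $c_*<2$ so close to $2$ that $\rho>1$ for these parameters. For the rest of the proof $\LL$, $\rho$ and $\phi$ refer to them. Fix $p\in(1,\rho)$.

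Let $w(y):=2-e^{-y}$. The function $\LL w+p\,w$ is bounded above, and it is negative near $0$. Since $\phi$ is positive and increasing, $\Phi:=\phi+\eps w$ satisfies $\LL\Phi\le-p\,\Phi$ for small $\eps>0$. Hence $e^{pv}\Phi(\eta_v)$, set to $0$ after $\eta$ hits $0$, is a supermartingale. As $\Phi\ge\eps$, the process $\eta$ survives until time $v$ with probability at most $\eps^{-1}\Phi(\eta_0)\,e^{-pv}$.
\end{proof}

\section{Small perturbations}\label{s.small}

In this section $\lambda<\lambda_\kappa$, and $c_*$ and $p$ are given by Proposition~\ref{p.surv}. We write $\osc(f;I)$ for the oscillation of $f$ on $I$.

\subsection{The reverse flow}

Let $F_T(z):=g_T^{-1}(W_T+z)$. For $y>0$ and $r\in[0,T]$, put
$$
Z_r=X_r+iY_r:=g_{T-r}\bigl(F_T(iy)\bigr)-W_{T-r}\,,\qquad V_r:=W_T-W_{T-r}\,.
$$
Then $Z_0=iy$, $Z_T=F_T(iy)$ and
\begin{equation}\label{e.rev}
Z_r=Z_0+V_r-\int_0^r\frac2{Z_s}\,ds\,.
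\end{equation}
For any solution of~\eqref{e.rev} in $\HH$, the drift of $X$ points toward $0$, and $Y'=2Y/|Z|^2$. Thus $Y$ is increasing, and
\begin{equation}\label{e.triv}
Y_r^2\le Y_0^2+4r\,,\qquad|X_r|\le|X_s|+\osc(V;[s,r])\quad\text{for }s\le r\,.
\end{equation}
Differentiating~\eqref{e.rev} in the initial point gives $\log|F_T'(iy)|=\int_0^T2\,(X^2-Y^2)/|Z|^4\,dr$. Consequently,
\begin{equation}\label{e.der}
y\,|F_T'(iy)|=Y_T\,\exp\Bigl(-\int_0^T\frac{4\,Y_r^2}{|Z_r|^4}\,dr\Bigr).
\end{equation}
We will show that $Y_r$ and $|Z_r|$ are both of order $\sqrt r$ at a positive proportion of the scales. The next lemma deals with one scale. Its point is that the conclusion holds for all perturbations and for arbitrarily small $Y_0$.

\begin{lemma}\label{l.lift}
Let $\beta$ be a Brownian motion on $[0,1]$. There is a constant $C=C(\kappa,\lambda)$ with the following property. For each $x\in(0,1)$ there are a number $y_*>0$ and an event $\mathcal G$ with $P(\mathcal G^c)\le C\,x^{2p}$ such that, on $\mathcal G$, every solution of~\eqref{e.rev} with
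$$
V=\sqrt\kappa\,\beta+k,\qquad k\in\mathcal H_{\lambda,1},\qquad|X_0|\le x,\qquad Y_0>0
$$
satisfies $Y_{1/2}\ge y_*$.
\end{lemma}

\begin{proof}
Define $A>0$ by $2/(1+A^{-2})=c_*$, and call a time interval a \emph{run} if $|X|\ge A\,Y$ throughout it. On a run, $X$ has a constant sign and $2|X|/|Z|^2\ge c_*/|X|$. So by Lemma~\ref{l.comp}, if $[s,s+t]$ is a run and $|X_s|\le x'$, then $\mathcal R(x',t)$ occurs for the increments of $\beta$ after time $s$.

Fix $\eps\in(0,1/2)$ with $p\,(2-3\eps)>2$. For small $\delta$ of the form $2^{-i}$, let $\mathcal A(\delta)$ be the event that
\begin{itemize}
\item the oscillation of $\sqrt\kappa\,\beta$ is at most $\delta^{1-\eps}/4$ on every interval of length $\delta^2$, and at most $\delta^{\eps/3}/4$ on every interval of length $2\delta^\eps$;
\item there is no $s\in\delta^2\Z\cap[0,1/2]$ such that $\mathcal R(\delta^{1-\eps},\delta^\eps)$ occurs for the increments of $\beta$ after time $s$.
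\end{itemize}
By Proposition~\ref{p.surv} and Gaussian tail bounds, $P(\mathcal A(\delta)^c)\le C\,\delta^{\,p(2-3\eps)-2}$. Choose a small $\delta_0$ such that the sum of these probabilities over $\delta\le\delta_0$ is at most $x^{2p}$, and set
$$
\mathcal G:=\mathcal R(x,1/4)^c\cap\bigcap_{\delta\le\delta_0}\mathcal A(\delta)\,.
$$
Then $P(\mathcal G^c)\le C\,x^{2p}$. If $\delta_0$ is small, then on $\mathcal G$ the two oscillation bounds also hold for $V$, with $1/2$ in place of $1/4$.

Suppose that $\mathcal G$ holds and that $Y_{1/2}<y_*$, where $y_*\le1\wedge\delta_0/(2A)$. Since $[0,1/4]$ is not a run, there is a time in this interval at which $|X|<A\,Y$. Let $r\in[1/4,1/2]$ be such that $|X_r|>A\,Y_r$, and let $s<r$ be the last time at which $|X_s|=A\,Y_s$. Take $\delta=2^{-i}$ with $A\,Y_s\le\delta<2A\,Y_s$.

If $r-s\ge2\delta^\eps$, then a run of length $\delta^\eps$ starts at the first point of $\delta^2\Z$ after $s$. By~\eqref{e.triv}, $|X|\le\delta^{1-\eps}$ at that point, which contradicts $\mathcal A(\delta)$. Hence $r-s<2\delta^\eps$, and~\eqref{e.triv} gives $|X_r|\le\delta^{\eps/3}\le(2A\,Y_r)^{\eps/3}$.

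It follows that $|Z_r|\le C\,Y_r^{\eps/3}$ for every $r\in[1/4,1/2]$. On this interval, therefore,
$$
\frac d{dr}\,Y_r^{2\eps/3}=\frac{4\eps}3\,\frac{Y_r^{2\eps/3}}{|Z_r|^2}\ge c>0\,,
$$
and $Y_{1/2}^{2\eps/3}\ge c/4$. This is a contradiction if $y_*$ is small.
\end{proof}

\subsection{Derivative estimate}

Extend $B$ to a two-sided Brownian motion, and let $R$ be a large integer. For $n\ge1$ and $S\in R^{-n}\Z\cap[0,1]$, consider the \emph{blocks}
$$
I_j:=[S-R^{-j},\,S-R^{-j-1}]\,,\qquad0\le j<n\,,
$$
and put $I_n:=[S-R^{-n},S]$. For $0\le j\le n$ let
$$
\Omega_j:=R^{j/2}\,\osc\bigl(B;[S-R^{-j},S]\bigr).
$$
Let $\mathcal G_j$ be the event of Lemma~\ref{l.lift} with $x:=\sqrt{2/R}\,(\sqrt\kappa\log R+\lambda)$, applied to the time reversal of $B$ on $I_j$, rescaled to unit time. Call $I_j$ \emph{good} if $\mathcal G_j$ holds and $\Omega_j\vee\Omega_{j+1}\le\log R$.

\begin{lemma}\label{l.good}
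There are $R$ and $a>0$ such that a.s., for all large $n$ and all $S\in R^{-n}\Z\cap[0,1]$, at least $a\,n$ of the blocks are good.
\end{lemma}

\begin{proof}
Fix $p'\in(1,p)$ and $a>0$ with $p'(1-2a)>1$. The events $\mathcal G_j$ are independent, and $P(\mathcal G_j^c)\le R^{-p'}$ when $R$ is large. So the probability that fewer than $2an$ of them occur is at most $2^nR^{-p'(1-2a)n}$.

The variables $\omega_j:=R^{j/2}\osc(B;I_j)$, $0\le j\le n$, are independent and satisfy $E\,e^{c\,\omega_j^2}\le e$ for a universal $c>0$. Hence $\sum_j\omega_j^2\le C\,n\log R$ outside an event of probability $R^{-2n}$, where $C$ is universal. Since $\Omega_j\le\sum_{i\ge j}R^{-(i-j)/2}\omega_i$, Young's inequality gives $\sum\Omega_j^2\le4\sum\omega_j^2$. Off that event, then, at most $4Cn/\log R$ of the $\Omega_j$ exceed $\log R$, and each of them spoils at most two blocks.

Take $R$ so large that $8C/\log R\le a$ and $2R^{1-p'(1-2a)}<1$. There are $R^n+1$ choices of $S$, and the Borel--Cantelli lemma completes the proof.
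\end{proof}

The remainder of the proof of Theorem~\ref{t.main}(i) is deterministic. We fix a path $B$ that is H\"older-$1/3$ on $[0,1]$ and satisfies the conclusion of Lemma~\ref{l.good}. Constants denoted by $C$ may now depend on $B$ and $\ell$, but not on $h$ or $T$.

Let $h\in\mathcal H_{\lambda,\ell}$, $W=\sqrt\kappa B+h$ and $T\in(0,1]$. Given a large $n$, choose $S$ with $T\in I_n$. Suppose that $I_j$ is good and that $R^{-j}\le T\wedge\ell$. Then $I_j\subset[0,T]$, and the reverse flow from time $T$ passes through $I_j$. By~\eqref{e.triv}, it enters this block with
$$
|X|\le(\sqrt\kappa\,\Omega_{j+1}+\lambda)\,R^{-(j+1)/2}\le x\,|I_j|^{1/2}.
$$
Lemma~\ref{l.lift} and Brownian scaling now show that, whatever the starting point $iy$ is,
\begin{equation}\label{e.Ylow}
Y\ge y_*\,|I_j|^{1/2}\quad\text{from the middle of the passage through $I_j$ onward.}
\end{equation}

\begin{prop}\label{p.der}
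There is an $\alpha_0=\alpha_0(\kappa,\lambda)>0$ such that $|F_T'(iy)|\le C\,y^{\alpha_0-1}$ for all $h\in\mathcal H_{\lambda,\ell}$, $T\in[0,1]$ and $y\in(0,1]$.
\end{prop}

\begin{proof}
By~\eqref{e.der} and~\eqref{e.triv} we have $y|F_T'(iy)|\le Y_T\le y+2\sqrt T$, so it is enough to consider small $y$. Let $R^{-(n+1)/2}<y\le R^{-n/2}$. If $T\le R^{-an/2}$, the bound just given suffices.

Otherwise, for large $n$, at least $an/3$ good blocks satisfy $R^{-j}\le T\wedge\ell$. In such a block $|Z|\le(\sqrt\kappa\log R+\lambda+3)R^{-j/2}$, by~\eqref{e.triv}. In view of~\eqref{e.Ylow}, the second half of the passage contributes at least a constant $c_1=c_1(\kappa,\lambda)>0$ to the integral in~\eqref{e.der}. Thus $y|F_T'(iy)|\le3\,e^{-c_1an/3}$.
\end{proof}

\subsection{The curves}

\begin{proof}[Proof of Theorem~\ref{t.main}{\rm(i)}]
By Proposition~\ref{p.der}, the limit $\gamma^h(t):=\lim_{y\searrow0}F_t(iy)$ exists, and
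\begin{equation}\label{e.tip}
|\gamma^h(t)-F_t(iy)|\le C\,y^{\alpha_0}.
\end{equation}
Let $t\le\tilde t$ and $\Delta:=\|h-\tilde h\|_\infty+\tilde t-t$. To prove~\eqref{e.holder} we may assume that $0<\Delta\le1$. Let $Z$ and $\tilde Z$ be the reverse flows started from $iy$ that correspond to $(h,t)$ and $(\tilde h,\tilde t)$. Their driving terms satisfy $|V-\tilde V|\le C\Delta^{1/3}$ on $[0,t]$. The derivative of $Z-\tilde Z-(V-\tilde V)$ is $2(Z-\tilde Z)/(Z\tilde Z)$, and
$$
\int_0^t\frac{2\,dr}{|Z\tilde Z|}\le\int_0^t\frac{dr}{|Z|^2}+\int_0^t\frac{dr}{|\tilde Z|^2}=\frac12\log\frac{Y_t\tilde Y_t}{y^2}\le\log\frac3y\,.
$$
Gronwall's inequality therefore gives $|Z_t-\tilde Z_t|\le C\Delta^{1/3}/y$. Also, $|\tilde Z_{\tilde t}-\tilde Z_t|\le2\Delta/y+C\Delta^{1/3}$. Taking $y=\Delta^{1/6}$ and using~\eqref{e.tip}, we obtain~\eqref{e.holder}.

Theorem~4.1 of~\cite{RS} states that if $\lim_{y\searrow0}F_t(iy)$ exists for all $t$ and is continuous in $t$, then $W$ generates this curve. So $W$ generates $\gamma^h$.

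Finally, let $0\le s<T\le1$. For some large $n$ there is a good block with $R^{-j}\le(T-s)\wedge\ell$. By~\eqref{e.Ylow} and~\eqref{e.triv}, the point $Z_{T-s}$ stays in a compact subset of $\HH$ as $y\searrow0$. Since $F_T(iy)=F_s(Z_{T-s})$, we get $\gamma^h(T)\in F_s(\HH)=H_s$. Hence $\gamma^h(T)\notin\R\cup\gamma^h[0,s]$, and the curve is simple.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.dyn}]
Fix $\lambda\in(0,\lambda_\kappa)$. By the Cauchy--Schwarz inequality, every convergent sequence in the energy norm lies in a single class $\mathcal H_{\lambda,\ell}$. This gives the first assertion.

For the second, let $K$ be a compact set of paths, of positive Wiener measure, on which the first assertion holds. Put $d(\omega):=\inf\{\|h'\|_{L^2}:\omega-h\in K\}$. The set $\{d<\infty\}$ is invariant under Cameron--Martin shifts, so it has full measure. If $d(\omega)<\infty$, then $\sqrt\kappa\,\omega$ generates a simple curve.

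The function $(d/n)\wedge1$ is $1/n$-Lipschitz in Cameron--Martin directions. By~\cite{ES} it lies in the Sobolev space $\mathbb D^{1,2}$, with gradient bounded by $1/n$. Its Sobolev norm thus tends to $0$, and it equals $1$ on the open set $\{d>n\}$. Therefore $\{d=\infty\}$ has capacity zero, and the Ornstein--Uhlenbeck process a.s.\ never visits it~\cite{fuk}.
\end{proof}

\section{Large perturbations}\label{s.large}

\subsection{A criterion}

For $x>0$, and as long as $X_t:=g_t(x)-W_t$ is positive, define
$$
u_t:=\int_0^t\frac{ds}{X_s^2}\,,\qquad\theta_t:=\frac{g_t'(x)}{X_t}=\frac{e^{-2u_t}}{X_t}\,.
$$
We call $u$ the \emph{clock}. By Lemma~2.1 of~\cite{SZ}, a large value of $\theta$ forces the curve to be close to $x$. In the situation below, the hull repeatedly enters and leaves a pocket around $x$ without coming close to $x$.

\begin{prop}\label{p.crit}
Let $W$ be continuous on $[0,T]$, and suppose that $X_t>0$ for $t<T$. If
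$$
u_T=\infty\,,\qquad\sup_{t<T}\theta_t<\infty\,,\qquad\int_0^T\theta\,du<\infty\,,\qquad\limsup_{t\nearrow T}\theta_t>0\,,
$$
then $W$ does not generate a curve on $[0,T]$.
\end{prop}

\begin{proof}
For complex $w$ with $|w|\le\eps$, let $D_t:=g_t(x+w)-g_t(x)$. From~\eqref{e.loewner},
$$
D_t=w\,g_t'(x)\,\exp\Bigl(2\int_0^t\frac D{X+D}\,du\Bigr).
$$
Take $\eps$ so small that $\eps\sup\theta\le1/4$ and $8\eps\int\theta\,du\le1/10$. As long as $|D|\le2\,|w|\,g'(x)$, we have $|D/(X+D)|\le4\eps\theta$, so the exponent is at most $1/10$ in modulus. By continuity these bounds persist for all $t<T$.

Consequently, the open disk of radius $\eps/2$ about $z:=x+i\eps/2$ lies in $H_t$ for all $t<T$. Moreover, $A_t(z):=\arg(g_t(z)-W_t)$ is comparable to $\eps\,\theta_t$. The hypotheses imply $\liminf\theta_t=0<\limsup\theta_t$, so $A_t(z)$ has no limit as $t\nearrow T$.

Now suppose that $W$ generates $\gamma$, and let $t<t'<T$. The function $A_{t'}-A_t$ is harmonic in $H_{t'}$ and bounded by $\pi$. Run a planar Brownian motion from $z$ until it leaves $H_{t'}$, at a point $\zeta$. Assume that $\zeta\notin\gamma[t,t']$. Then the motion also leaves $H_t$ at this time, and its image under $g_t$ a.s.\ converges to a real point $x'\ne W_t$. Since $\partial H_t$ is locally connected, $g_t^{-1}$ is continuous on $\overline\HH$. It therefore maps a half disk about $x'$ to a connected set that avoids $\gamma[0,t']$, and hence into $H_{t'}$. So $x'$ is outside the closed hull generated during $[t,t']$, and its Loewner trajectory stays on one side of $W$ during this interval. It follows that $A_t$ and $A_{t'}$ have the same limit, $0$ or $\pi$, along the Brownian path.

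We conclude that $|A_{t'}(z)-A_t(z)|\le\pi\,P(\zeta\in\gamma[t,t'])$. By the Beurling estimate, the right side is at most $C\,(\operatorname{diam}\gamma[t,T]/\eps)^{1/2}$, which tends to $0$ as $t\nearrow T$. Thus $A_t(z)$ converges, a contradiction.
\end{proof}

From now on $\kappa\in(0,8)$. A \emph{control} is a continuous nondecreasing function $h$ with $h(0)=0$, and the controlled flow solves
$$
dX=\frac2X\,dt-\sqrt\kappa\,dB-dh\,.
$$
The solution with $h=0$ is the \emph{free flow}; it is denoted by $\hat X$, and its clock by $\hat u$. By It\^o's formula, $\log\theta$ for the free flow, viewed as a function of its clock, is a Brownian motion with variance $\kappa$ and drift $-\nu$, where
$$
\nu:=4-\kappa/2\in(0,4)\,.
$$
So $\theta$ decreases when left alone. We next show that a control of norm above $\lambda_\kappa$ can raise it by any factor, with probability bounded away from zero.

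\subsection{Raising the ratio}

\begin{lemma}\label{l.block}
Consider~\eqref{e.eta} with a parameter $\lambda_0>\lambda_\kappa$. There are an integer $R\ge2$, constants $y_1,C>0$, and an event $\mathcal B$ determined by $\tilde\beta$ on $[0,\log R]$, such that $q:=P(\mathcal B)>1/R$ and the following holds on $\mathcal B$. Every solution with $\eta_0\in[y_1,y_1+2]$ stays in $[1/C,C]$ during $[0,\log R]$, ends in $[y_1,y_1+2]$, and satisfies $\int_0^{\log R}b'(\eta_v)\,dv\le-\log2$.
\end{lemma}

\begin{proof}
Write $\eta^y$ for the solution started from $y$, and $J^y_v:=\partial_y\eta^y_v=\exp\int_0^vb'(\eta^y)$. Since $b'(y)=2/y^2-1/2$ is decreasing, $J^y$ is decreasing in $y$.

As $\rho(\kappa,\lambda_0)<1$, there is a compact interval $I=[a_1,a_2]\subset(0,\infty)$ on which the principal Dirichlet eigenvalue $\rho_I$ of $-\LL$ is less than $1$. Fix $y_0$ in its interior. Optional sampling for the bounded eigenfunction shows that $\eta^{y_0}$ stays in $I$ during $[0,v_0]$ with probability at least $c\,e^{-\rho_Iv_0}$. On this event, for $y_1>y_0$, the difference $D:=\eta^{y_1}-\eta^{y_0}$ is positive and satisfies
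$$
D'=D\,\Bigl(\frac2{\eta^{y_0}\eta^{y_1}}-\frac12\Bigr),\qquad\text{hence}\qquad
b'(\eta^{y_1})\,D\le D'\le\frac2{a_1}-\frac D2\,.
$$
Therefore
$$
D_{v_0}\le\frac4{a_1}+D_0\,e^{-v_0/2},\qquad J^{y_1}_{v_0}\le\frac{D_{v_0}}{D_0}\le\frac4{a_1(y_1-y_0)}+e^{-v_0/2}.
$$
Fix $y_1$ so large that, for all large $v_0$, the last bound is at most $\frac12e^{-8/a_1^2}$. For large $v_0$ we also have $\eta^{y_1}_{v_0}\in[a_1,a_2+4/a_1+1]$.

Let $\mathcal B$ be the event that, in addition, during the next unit of time $\eta^{y_1}$ stays in $[a_1/2,\,y_1+a_2+4/a_1+2]$ and ends in $[y_1,y_1+1]$. This has conditional probability bounded below independently of $v_0$. Hence $P(\mathcal B)>e^{-v_0-1}$ for large $v_0$, and we choose such a $v_0$ with $R:=e^{v_0+1}$ an integer. On $\mathcal B$ we have $J^y_{v_0+1}\le1/2$ for all $y\ge y_1$. In particular, $[y_1,y_1+2]$ is mapped into itself. The solutions stay above $a_1/2$, so $J$ is bounded throughout, and the upper bound on $\eta$ follows.
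\end{proof}

\begin{lemma}\label{l.ascent}
Let $\lambda>\lambda_\kappa$. There are $c,C>0$ such that for every $\Theta>1$ there are a point $x_0\in[c,C]$ and an event of probability at least $c$ on which the following holds. For some control $h$ with $\nh h\le\lambda$ and some $t_1\le1$, the flows started from $x_0$ satisfy $\theta_{t_1}\ge\Theta\,\theta_0$, $\hat X\ge c$ on $[0,t_1]$, and
\begin{equation}\label{e.ascent}
\sup_{s\le t}\theta_s+\int_0^t\theta\,du\le C\,\theta_t\qquad\text{for all }t\le t_1\,.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda_0\in(\lambda_\kappa,\lambda)$ and apply Lemma~\ref{l.block}. Let $n$ be large. No constant below depends on $n$.

For $T\in R^{-n}\Z\cap[1,2)$, consider~\eqref{e.back} and~\eqref{e.eta} with the parameter $\lambda_0$. Let $\mathcal E(T)$ be the event that $\mathcal B$ occurs on each of the intervals $r\in[R^{-j-1},R^{-j}]$, $0\le j<n$. Then $P(\mathcal E(T))=q^n$. If $R^{-i}\le T'-T<R^{1-i}$, then the intervals with $j\ge i$ for $T'$ involve only increments of $B$ after time $T$. Hence $P(\mathcal E(T)\cap\mathcal E(T'))\le q^{2n-i}$. The number $N$ of those $T$ for which $\mathcal E(T)$ holds thus satisfies
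$$
EN=(Rq)^n,\qquad E(N^2)\le EN+2R\,(EN)^2\sum_{i\ge1}(Rq)^{-i}.
$$
Since $Rq>1$, the second moment method gives $P(N>0)\ge c$.

On $\mathcal E(T)$, start $\eta$ from $y_1$ at $r=R^{-n}$ and run it until $r=1$. It stays in $[1/C,C]$, and for $r\le r'$ we have $\exp\int_{\log r}^{\log r'}b'(\eta)\,dv\le C\,(r/r')^\mu$, where $\mu:=\log2/\log R$. Read forward in time, $X^\circ_t:=\xi_{T-t}$ is a controlled flow whose control $h^\circ$ has derivative $\lambda_0/(2\sqrt{T-t})$. For this flow,
$$
\frac{\theta_{T-r'}}{\theta_{T-r}}=\frac{\eta_{\log r}}{\eta_{\log r'}}\,\exp\int_{\log r}^{\log r'}b'(\eta)\,dv\,.
$$
So on the interval where it is defined,
\begin{equation}\label{e.chain}
X^\circ_t\asymp\sqrt{T-t}\,,\qquad\frac{\theta_s}{\theta_t}\le C\,\Bigl(\frac{T-t}{T-s}\Bigr)^\mu\quad\text{for }s\le t\,.
\end{equation}

It remains to make the starting time and the starting point deterministic. Fix a small $d_0>0$. One of the times $s_0\in\{\frac12,\frac34,1,\frac54\}$ satisfies $T-s_0\in[\frac12,\frac34)$, and $X^\circ_{s_0}$ lies in one of boundedly many intervals $(x_0-d_0,x_0]$. By the pigeonhole principle, some deterministic pair $(s_0,x_0)$ is realized with probability at least a constant $c>0$. Shift time so that $s_0=0$. On an event of probability at least $c$, there is then a flow $X^\circ$ on $[0,t_1]$, $t_1:=T-R^{-n}$, which obeys~\eqref{e.chain} and has $d:=x_0-X^\circ_0\in[0,d_0]$.

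Put $X_t:=X^\circ_t+d\,(1-4t)^+$. This is the flow from $x_0$ for a function $h$ such that $h'-(h^\circ)'$ is $O(d_0)$ and is supported on $[0,1/4]$. For small $d_0$ we thus have $\nh h\le\lambda$ and $h'\ge\lambda_0/4$ on $[0,t_1]$. The passage from $X^\circ$ to $X$ changes $X$ and $\theta$ by bounded factors, so~\eqref{e.chain} holds for $X$ too. As $du\asymp dt/(T-t)$, this implies~\eqref{e.ascent}. It also gives $\theta_{t_1}\ge c\,2^n\theta_0$, and we choose $n$ accordingly.

Finally, we bound the free flow from below. The difference $D:=\hat X-X$ is nonnegative and satisfies $D'\ge h'-2D/X^2$. Hence $D_t\ge(\lambda_0/16)\,e^{-2u_t}$ for $t\ge1/4$. By~\eqref{e.chain}, this gives $\hat X_t\ge c\,(T-t)^{1/2-\mu}$. For $t\le s\le t_1$, the equation for $X$ shows that
\begin{equation}\label{e.free}
\hat X_t-\hat X_s\le\sqrt\kappa\,(B_s-B_t)\le X_t+\int_t^s\frac2X\,,
\end{equation}
and the right side is at most $C\sqrt{T-t}$. Choose a constant $r_1<1/4$ with $c\,r_1^{-\mu}\ge2C$. Then $\hat X\ge C\sqrt{r_1}$ after time $T-r_1$, while $\hat X\ge X\ge c\sqrt{r_1}$ before it.
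\end{proof}

To iterate, we need to stop at a stopping time for the filtration $(\mathcal F_t)$ of $B$. In the next lemma the flow starts from $X_0=1$, and $\theta_t:=\theta_0\,e^{-2u_t}/X_t$ has an arbitrary initial value $\theta_0$. This is the form that $\theta$ takes after a shift and a rescaling of time.

\begin{lemma}\label{l.trial}
Let $\lambda>\lambda_\kappa$ and $\delta>0$. There are constants $U,C,p_0>0$, and $p_\eps>0$ for each $\eps\in(0,1)$, with the following property. Let $\vartheta\in(0,1)$ and $\theta_0\le\vartheta/C$. Call $(\sigma,h)$ a \emph{trial} if $\sigma\in[1,\infty]$ is a stopping time and, on the event $\{\sigma<\infty\}$ of \emph{success}, $h$ is an $\mathcal F_\sigma$-measurable control on $[0,\sigma]$ such that
$$
h=0\text{ on }[0,1],\qquad h\le\delta,\qquad\nh h\le\lambda,\qquad\hat u_\sigma\le U,\qquad\theta_\sigma=\vartheta\,.
$$

{\rm(a)} There is a trial that succeeds with probability at least $p_0$, and then has $\sup_{[0,\sigma]}\theta\le\vartheta$ and $\int_0^\sigma\theta\,du\le C\vartheta$.

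{\rm(b)} If $\vartheta<\eps/2$, there is a trial that succeeds with probability at least $p_\eps$, and then has $1\le\sup_{[0,\sigma]}\theta\le2$ and $\int_0^\sigma\theta\,du\le C\eps$.
\end{lemma}

\begin{proof}
(a) Fix a small $\delta_0\le\delta/\lambda$, and take $x_0$ from Lemma~\ref{l.ascent} with $\Theta$ large. With probability bounded below, the free flow stays in $[1/2,2]$ during $[0,1]$, and then hits $\delta_0x_0$ before time $2$ without exceeding $2$. Up to that moment the clock is bounded and $\theta$ changes by bounded factors. From that moment on we use Lemma~\ref{l.ascent}, with space scaled by $\delta_0$.

Let $\mathcal K$ be the set of controls on $[0,3]$ that vanish on $[0,1]$ and satisfy $h\le\delta$ and $\nh h\le\lambda$. We have shown that there are constants $p_0,c_2,C_2>0$ such that the following has probability at least $2p_0$. For some $h\in\mathcal K$, the process $\theta$ stays below $2\theta_0$ on $[0,1]$ and reaches $2\vartheta$ before time $3$, and up to that time $\hat X>c_2$ and $\int\theta\,du<C_2\vartheta$.

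For a deterministic $h\in\mathcal K$, let $\sigma_h$ be the first time at which $\theta=\vartheta$, provided that it lies in $[1,3]$ and that up to this time $\hat X>c_2$ and $\int\theta\,du<C_2\vartheta$. Otherwise let $\sigma_h:=\infty$. This is a stopping time. The flow depends continuously on $h$ in the uniform norm. So on the event above, $\sigma_h<\infty$ for all $h$ in a nonempty open subset of $\mathcal K$.

Fix a dense sequence in $\mathcal K$, and take its shortest initial segment for which $\sigma:=\min_h\sigma_h$ is finite with probability at least $p_0$. Use the first control that attains the minimum. Since $\hat u_\sigma\le3/c_2^2$, this proves (a). The construction is measurable in $\theta_0$ and $\vartheta$.

(b) Use (a) with $\eps$ in place of $\vartheta$, and call the resulting time $\sigma'$. On success, keep $h$ constant after $\sigma'$. From then on $\log\theta$ is, in its clock, a Brownian motion with drift $-\nu<0$. With a probability that is positive and depends only on $\eps$ and $\kappa$, the process $\theta$ reaches $1$ before $\eps/2$, never exceeds $2$, and has total integral at most $\eps$. Indeed, by the support theorem it can rise to $3/2$ and fall to a very low level within clock time $\eps/4$, after which the negative drift takes over.

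Let $\sigma$ be the first time after reaching $1$ at which $\theta=\vartheta$, if these requirements have been met up to that time. Otherwise let $\sigma:=\infty$. On success, $\theta\ge\vartheta$ on $[\sigma',\sigma]$, so $X\le(\theta_0/\vartheta)\,e^{-2u}$ there. This implies
$$
\sigma-\sigma'=\int_{\sigma'}^\sigma X^2\,du\le1\,,\qquad
X_{\sigma'}+\int_{\sigma'}^\sigma\frac{2\,dt}X=X_{\sigma'}+2\int_{\sigma'}^\sigma X\,du\le\frac{2\theta_0}\vartheta\,.
$$
If $C\ge4/c_2$, then~\eqref{e.free} gives $\hat X\ge c_2/2$ on $[0,\sigma]$. So $U:=16/c_2^2$ works in both (a) and (b).
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{t.main}{\rm(ii)}]
Choose $\lambda'>\lambda_\kappa$ and $\delta>0$ with $\lambda'+2\delta\le\lambda$, and apply Lemma~\ref{l.trial} to $\lambda'$ and $\delta$. Let $\vartheta_k:=\exp(-k^{3/4})$, and fix a large $k_0$. We start the flow from $x:=1/\vartheta_{k_0}$ at time $\tau_{k_0}:=0$ and proceed in cycles.

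Cycle $k$ begins at a stopping time $\tau_k$. At that time $h$ has been defined on $[0,\tau_k]$, it is $\mathcal F_{\tau_k}$-measurable, and $\theta_{\tau_k}=\vartheta_k$. Run the free flow from there, with its clock $\hat u$ reset to $0$. Let $\mathcal N_k$ be the event that along this flow
\begin{equation}\label{e.N}
|\log\theta-\log\vartheta_k+\nu\,\hat u|\le k^{2/3}\qquad\text{for all }\hat u\le2k\,.
\end{equation}
At each of the clock times $k+iU$, $0\le i<\lfloor k/U\rfloor$, begin a trial with target $\vartheta_{k+1}$, rescaled by the current value of $X$, provided that $\theta\le\vartheta_{k+1}/C$ at that time. On $\mathcal N_k$ this proviso always holds.

The first trial of the cycle is of type (b) with $\eps:=2^{-N-1}$, where $N$ is the number of successes of type (b) in earlier cycles. If $\vartheta_{k+1}\ge\eps/2$, it is of type (a) instead. All the other trials are of type (a). The outcome of each trial is known by the time the next one is due. After a failure we go on with the free flow, so $h$ stays constant. At the first success we adopt the control of that trial and let $\tau_{k+1}$ be its final time. If there is no success, the construction stops.

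Given $\mathcal F_{\tau_k}$, the probability that $\mathcal N_k$ fails or that there is no success is at most
$$
C\exp(-c\,k^{1/3})+(1-p_0)^{\lfloor k/U\rfloor-1}.
$$
Let $\mathcal E$ be the event that all cycles are completed and all the $\mathcal N_k$ hold. Then $P(\mathcal E)\to1$ as $k_0\to\infty$. While $N$ is constant, the conditional probability of a success of type (b) in cycle $k$ is at least $p_\eps/2$ for all large $k$. By the conditional Borel--Cantelli lemma, a.s.\ on $\mathcal E$ there are infinitely many successes of type (b). For the rest of the proof we work on this event.

\medskip\noindent\emph{The total time is finite.}
Cycle $j$ advances the clock by at least $j$, and $X=g'(x)/\theta$ with $g'(x)=e^{-2u}$. By~\eqref{e.N}, the free flow of cycle $k$ therefore satisfies
$$
\hat X\le\exp\Bigl(-2\sum_{k_0\le j<k}j+Ck\Bigr)
$$
up to clock time $2k$. Since $dt=\hat X^2\,d\hat u$, the limit $T:=\lim_k\tau_k$ is at most a deterministic constant $M=M(k_0)$.

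\medskip\noindent\emph{The norm of $h$ is at most $\lambda$.}
Let $x_k$ be the value of $X$ at the start of the successful trial of cycle $k$, and let $v_k\in[k,2k]$ be the value of $\hat u$ at that time. By~\eqref{e.N}, the corresponding value of $\log\theta$ is $-\nu v_k+O(k^{3/4})$. Between two consecutive such times, $g'(x)$ is multiplied by at most $e^{-2v_{k+1}}$. Hence
$$
\log\frac{x_{k+1}}{x_k}\le(\nu-2)\,v_{k+1}-\nu\,v_k+O(k^{3/4})\le-\min\{4-\nu,\,2\}\,k+O(k^{3/4})\,.
$$
As $\nu<4$, we get $x_{k+1}\le x_k/2$ when $k_0$ is large.

The successful trial of cycle $k$ begins with an interval of length $x_k^2$ on which $h$ is constant. In the remaining part of the trial, which we call the $k$th active interval, $h$ has norm at most $\lambda'$ and increases by at most $\delta x_k$. Outside the active intervals $h$ does not change.

Let $s<t$, and let $k$ be the first index whose active interval meets $(s,t)$. That interval contributes at most $\lambda'\sqrt{t-s}$ to $h(t)-h(s)$. If a later one contributes as well, then $t-s\ge x_{k+1}^2$. In that case all the later ones together contribute at most $2\delta x_{k+1}\le2\delta\sqrt{t-s}$. Thus $h$, continued as a constant after time $T$, satisfies $\nh h\le\lambda$.

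\medskip\noindent\emph{There is no curve.}
Clearly $u_T=\infty$ and $\sup\theta\le2$. The infinitely many successes of type (b) give $\limsup_{t\nearrow T}\theta_t\ge1$. The contribution to $\int\theta\,du$ of the free part of cycle $k$ is at most $2k\exp(-k^{3/4}+k^{2/3})$. The adopted trials of type (a) contribute at most $C\sum_k\vartheta_k$, and those of type (b) at most $C\sum_N2^{-N-1}$. So $\int_0^T\theta\,du<\infty$, and by Proposition~\ref{p.crit} the function $\sqrt\kappa B+h$ does not generate a curve on $[0,M]$.

\medskip
Brownian scaling preserves the law of $B$, the norm $\nh{\cdot}$ and the property of generating a curve. We may therefore replace $[0,M]$ by $[0,1]$. The assertion of (ii) thus holds on an event of probability $P(\mathcal E)$, and letting $k_0\to\infty$ completes the proof.
\end{proof}

\end{document}
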